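\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tA}{\widetilde{\mathcal{A}}}
\newcommand{\cb}{{\rm cb}}
\newcommand{\op}{{\rm op}}
\newcommand{\id}{{\rm id}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\re}{Re}

\title[Derivations, semi-groups and the W$^\ast$CMAP]{$L_2$-derivations, quantum Markov semi-groups and the complete metric approximation property}
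\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive completely bounded approximation properties from first cohomology. Suppose that the generator $\Delta$ of a quantum Markov semi-group on a finite von Neumann algebra $M$ is the square of a derivation into a multiple of the coarse bimodule. We show that if $e^{-T\Delta}$ is trace class for some $T$, then $M$ has the weak-$\ast$ complete metric approximation property and is strongly solid. As a result, a group with a linearly growing $\ell_2$-cocycle length has Cowling-Haagerup constant 1. This includes all hyperbolic groups of conformal dimension less than 2. For the free Laplacian of a tuple we show that a compact resolvent implies exactness and the Akemann-Ostrand property. If the conjugate variables are Lipschitz, it also implies the trace class condition.
\end{abstract}

\maketitle

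\section{Introduction}

The purpose of this paper is to show that a derivation into the coarse bimodule can produce finite rank completely contractive approximations of a von Neumann algebra. Such derivations and such approximations are the two inputs of a central argument in deformation/rigidity theory, where they have been treated as independent hypotheses.

\vspace{0.3cm}

Let $(e^{-t\Delta})_{t\geq 0}$ be a symmetric quantum Markov semi-group on a finite von Neumann algebra $M$. By Cipriani and Sauvageot \cite{CiSa}, $\Delta=\delta^\ast\delta$ for a closed derivation $\delta$. Suppose that $\Delta$ has compact resolvent and that the target of $\delta$ is weakly contained in the coarse bimodule. Peterson's method then shows that $M$ is solid; see \cite{Pet}, and \cite{KuWi} for a recent general version. If in addition $M$ has the weak-$\ast$ complete metric approximation property (W$^\ast$CMAP), then $M$ is strongly solid by the work of Ozawa and Popa \cite{OPa}, \cite{OPb}, in the form of \cite[Appendix A]{Cas}.

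Caspers, Isono and Wasilewski \cite{CIW} gave a Hilbert-Schmidt criterion, called gradient-$\cS_2$, under which $\delta$ takes values in a multiple of the coarse bimodule. They also showed that suitable derivations imply the Akemann-Ostrand property AO$^+$. Here too an approximation property has to be supplied from elsewhere: local reflexivity for AO$^+$, and the W$^\ast$CMAP for strong solidity.

These approximation properties are usually established through special features of the example at hand. Such features include rank one Lie groups \cite{CoHa}, cube complexes \cite{GuHi}, \cite{Miz}, free products \cite{RiXu}, Wick formulas \cite{Avs} and the representation theory of quantum groups \cite{CFY}. We prove a criterion that involves only the derivation and the spectrum of $\Delta$. Call the semi-group \emph{strictly gradient coarse} if $\delta$ can be taken with values in a multiple of the coarse bimodule (Definition \ref{Dfn=SGC}).

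\vspace{0.3cm}

\noindent{\bf Theorem A.} Let $(e^{-t\Delta})_{t\geq0}$ be a strictly gradient coarse quantum Markov semi-group on $M$. Suppose that $\Tr(e^{-T\Delta})<\infty$ for some $T>0$. Then $M$ has the W$^\ast$CMAP and is strongly solid.

\vspace{0.3cm}

The trace condition says that the number of eigenvalues below $\lambda$ grows at most exponentially in $\lambda$. We assume no filtration, curvature bound, rapid decay or exactness. The hypothesis on the bimodule cannot be omitted. Indeed, the walls of \cite{CSV} give a conditionally negative definite function of linear growth on $\mathbb{Z}_2\wr\mathbb{F}_2$, while the von Neumann algebra of this group fails the W$^\ast$CMAP \cite{OPa}.

For groups we obtain the following. Here $\Lambda_\cb$ is the Cowling-Haagerup constant.

\vspace{0.3cm}

\noindent{\bf Theorem B.} Let $\Gamma$ be a countable group with a 1-cocycle $b$ into a multiple of the regular representation, such that $\sum_{g} e^{-T\Vert b(g)\Vert^2}<\infty$ for some $T>0$. Then $\Lambda_\cb(\Gamma)=1$. This holds in particular if $\Gamma$ is finitely generated and $\Vert b(g)\Vert^2$ grows at least linearly in the word length. It also holds for every non-elementary hyperbolic group whose boundary has Ahlfors regular conformal dimension less than 2.

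\vspace{0.3cm}

These hyperbolic groups were known to have the Haagerup property \cite{Bou} and to satisfy $\Lambda_\cb<\infty$ \cite{Oza}. The value 1 was known for those that are cubulated \cite{GuHi}, \cite{Miz}.

\vspace{0.3cm}

If the derivation takes values in the bounded vectors, as the free difference quotient does, then a compact resolvent alone gives exactness. For such derivations this removes the hypotheses of filtration, eigenvalue growth and local reflexivity from the criterion of \cite{CIW}.

\vspace{0.3cm}

\noindent{\bf Theorem C.} Let $(e^{-t\Delta})_{t\geq0}$ be strictly gradient coarse, with derivation $\delta$ on $\cA\subseteq M$. Suppose that $\Delta$ has compact resolvent and that $\delta(a)$ is a bounded vector for every $a\in\cA$. Then the C$^\ast$-closure of $\cA$ is exact and $M$ satisfies AO$^+$.

\vspace{0.3cm}

Finally, for a large class of free Laplacians the trace condition follows from compactness. The class contains all free Gibbs laws with a polynomial potential, convex or not.

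\vspace{0.3cm}

\noindent{\bf Theorem D.} Let $x_1,\ldots,x_n$ be self-adjoint elements with Lipschitz conjugate variables. If their free Laplacian $\Delta$ has compact resolvent, then $\Tr(e^{-T\Delta})<\infty$ for some $T$. Consequently $C^\ast(1,x_1,\ldots,x_n)$ is exact, and $W^\ast(x_1,\ldots,x_n)$ has the W$^\ast$CMAP, satisfies AO$^+$ and is strongly solid.

\vspace{0.3cm}

We do not know whether a compact resolvent suffices in Theorem A in general, nor whether containment in a multiple of the coarse bimodule can be relaxed to weak containment.

\vspace{0.3cm}

We describe the proof of Theorem A. The idea of deforming $M$ inside $M\ast\cL(\mathbb{F}_\infty)$ along a coarse derivation is due to Shlyakhtenko \cite{Shl09}, and was developed in \cite{Dab}, \cite{DaIo}, \cite{Shl26}. These papers obtain homomorphisms into the free product from free stochastic differential equations, under regularity or non-explosion conditions. We need only a completely positive map that is isometric up to a small first order error. We construct such a map for every coarse derivation from a non-symmetric Dirichlet form.

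Pulling back the length semi-group of the free product gives a map $\Theta=\sum_d r^d\Theta_d$ on $M$, where the series converges in the completely bounded norm. At time step $T/k$, each $\Theta_d$ lies in the Schatten class $\cS_{2k}$, while the quadratic form of $1-\Theta$ is at most $\varepsilon/k$ on a given finite subset of $\cA$. Thus $\Theta^k$ is close to the identity and is a sum of Hilbert-Schmidt maps. These can be truncated to finite rank.

\vspace{0.3cm}

The paper is organized as follows. Section \ref{Sect=Prelim} contains the preliminaries. Section \ref{Sect=Deform} constructs the deformation. Section \ref{Sect=CMAP} gives the Schatten estimates and proves Theorems A and B. Section \ref{Sect=Exact} proves Theorems C and D.

\section{Preliminaries}\label{Sect=Prelim}

\subsection{General conventions and notation}
Throughout, $M$ has separable predual and $\tau$ is a faithful normal tracial state. We view $M$ as a subspace of $L_2(M)$. Inner products are linear in the first variable, and $\cS_p$ denotes the Schatten class. We write ucp for unital completely positive.

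The algebra $M$ has the {\bf W$^\ast$CMAP} if $\id_M$ lies in the point-$\sigma$-weak closure of the normal finite rank complete contractions on $M$. It is {\bf strongly solid} if the normalizer of every diffuse amenable von Neumann subalgebra generates an amenable von Neumann algebra.

\subsection{Semi-groups and derivations}
A {\bf quantum Markov semi-group} is a point-strongly continuous semi-group of normal ucp maps on $M$ that are symmetric with respect to $\tau$. On $L_2(M)$ it has the form $e^{-t\Delta}$ with $\Delta\geq0$. We set $\cE(x)=\Vert\Delta^{1/2}x\Vert_2^2$.

Let $K=\ell_2(\mathbb{N})$ with its usual conjugation. Let
\[
\cH=L_2(M)\otimes K\otimes L_2(M),
\]
with $M$ acting on the left of the first leg and on the right of the last leg. This bimodule carries the anti-unitary involution $J(\xi\otimes v\otimes\eta)=\eta^\ast\otimes\bar v\otimes\xi^\ast$.

\begin{dfn}\label{Dfn=SGC}
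The semi-group is {\bf strictly gradient coarse} if there are a $\sigma$-weakly dense unital $\ast$-subalgebra $\cA\subseteq M$ that is a core for $\Delta^{1/2}$, and a derivation $\delta:\cA\to\cH$ with $\Vert\delta(a)\Vert^2=\cE(a)$ for all $a\in\cA$.
\end{dfn}

We also write $\delta$ for the closure. Its domain is $\Dom(\Delta^{1/2})$, and $\delta^\ast\delta=\Delta$. By \cite[Theorem A]{CIW}, a semi-group that is gradient-$\cS_2$ with respect to a core $\cA$ is strictly gradient coarse.

We may assume that $\delta$ is {\bf real}, meaning that $\delta(a^\ast)=J\delta(a)$. Indeed, $\delta^\dagger(a)=J\delta(a^\ast)$ is a derivation with $\Vert\delta^\dagger(a)\Vert^2=\cE(a^\ast)=\cE(a)$. So we can replace $\delta$ by $\frac12(\delta+\delta^\dagger)\oplus\frac1{2i}(\delta-\delta^\dagger)$. Conversely, every densely defined closable real derivation into $\cH$ gives such a semi-group \cite{DaLi}.

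We use the following version of the theorem of Ozawa and Popa.

\begin{thm}[{\cite[Corollary B]{OPb}, \cite[Appendix A]{Cas}}]\label{Thm=OP}
Suppose that $M$ has the W$^\ast$CMAP. Suppose also that $M$ has a densely defined closable real derivation $\delta$ into a bimodule weakly contained in the coarse bimodule, and that $\delta^\ast\overline\delta$ has compact resolvent. Then $M$ is strongly solid.
\end{thm}

\subsection{The Fock space over $M$}
Fix $m\geq1$. Let $f_1,\ldots,f_m$ be the standard basis of $\C^m$ and set $L=K\otimes\C^m$. Put
\[
F=\bigoplus_{d\geq0}F_d,\qquad F_d=L_2(M)\otimes(L\otimes L_2(M))^{\otimes d},
\]
and let $P_d$ be the projection onto $F_d$. We call the factors $L_2(M)$ the {\bf legs} and the factors $L$ the {\bf letters}. Let $M$ act on the left of the first leg. For $v\in L$ set $\ell(v)\xi=1\otimes v\otimes\xi$ and $s(v)=\ell(v)+\ell(\bar v)^\ast$.

Let $\tM$ be the von Neumann algebra generated by $M$ and all $s(v)$. We use two standard facts about this construction, see \cite{Shl99}. First, $1\in F_0$ is a cyclic and separating trace vector, so that $F=L_2(\tM)$, and $\tM\cong M\ast\cL(\mathbb{F}_\infty)$. Second, a contraction $t$ of $L$ that commutes with conjugation has a second quantization $\widehat t$. This is the normal trace preserving ucp map on $\tM$ that applies $t$ to every letter.

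For $\xi=a_0\otimes v_1\otimes a_1\otimes\dots\otimes v_d\otimes a_d$ with $a_i\in M$, define $W(\xi)=\sum_{k+l=d}W_{k,l}(\xi)$, where
\[
W_{k,l}(\xi)=a_0\ell(v_1)a_1\cdots\ell(v_k)\,a_k\,\ell(\bar v_{k+1})^\ast a_{k+1}\cdots\ell(\bar v_d)^\ast a_d .
\]
We have $\ell(w)^\ast a\,\ell(v)=\tau(a)\langle v,w\rangle$. By induction on $d$, it follows that these {\bf Wick words} span the algebra generated by $M$ and the $s(v)$. Since $W(\xi)1=\xi$, we identify $W(\xi)$ with $\xi$.

The next estimate is of Ricard-Xu type \cite{RiXu}. We include a proof by the shift argument familiar from radial multipliers, see \cite{HoRi}.

\begin{lem}\label{Lem=Pd}
The projection $P_d$ restricts to a normal map on $\tM$ with $\Vert P_d\Vert_\cb\leq2(d+1)$.
\end{lem}
\begin{proof}
Using $F\ominus F_0=F\otimes(L\otimes L_2(M))$, define a normal $\ast$-endomorphism of $B(F)$ by $\rho(X)=0\oplus(X\otimes1)$. The operator $W_{k,l}(\xi)$ vanishes on $F_n$ for $n<l$ and maps $F_l$ to $F_k$. On $F_{l+n}$ it is the amplification of its restriction to $F_l$. Hence
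\[
W_{k,l}(\xi)-\rho(W_{k,l}(\xi))=W_{k,l}(\xi)P_l,\qquad W_{k,l}(\xi)=\sum_{n\geq0}\rho^n(W_{k,l}(\xi)P_l).
\]
Therefore the map
\[
X\mapsto\sum_{k+l=d}\ \sum_{n\geq0}\rho^n\big(P_k(X-\rho(X))P_l\big)
\]
fixes the Wick words of length $d$ and annihilates all others. Each inner sum is an amplification of $P_k(X-\rho(X))P_l$. It is therefore normal in $X$, with completely bounded norm at most 2. The Wick words span a $\sigma$-weakly dense subspace of $\tM$, so the lemma follows.
\end{proof}

\section{A completely positive deformation in the free product}\label{Sect=Deform}

In this section $(e^{-t\Delta})_{t\geq0}$ is any strictly gradient coarse semi-group, and $\delta$ is real. We make no spectral assumption.

\subsection{A non-symmetric Dirichlet form}
Let $\tA$ be the $\ast$-algebra generated by $\cA$ and the $s(v)$. It is spanned by the Wick words with legs in $\cA$. Write $v\in L$ as $\sum_i v^{(i)}\otimes f_i$. For $\xi=a_0\otimes v_1\otimes\dots\otimes v_d\otimes a_d\in\tA$ and $1\leq i\leq m$, set
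\begin{align*}
\nabla_0\xi&=\sum_{r=0}^d a_0\otimes\dots\otimes v_r\otimes\delta(a_r)\otimes v_{r+1}\otimes\dots\otimes a_d,\\
\nabla_i\xi&=\sum_{r=1}^d(a_0\otimes\dots\otimes a_{r-1})\otimes v_r^{(i)}\otimes(a_r\otimes\dots\otimes a_d).
\end{align*}
We view these as vectors in the $\tM$-$\tM$ bimodule $\widetilde\cH=F\otimes K\otimes F$. The $r$-th summands lie in $F_r\otimes K\otimes F_{d-r}$ and $F_{r-1}\otimes K\otimes F_{d-r}$ respectively.

\begin{lem}
The maps $\nabla_0,\ldots,\nabla_m:\tA\to\widetilde\cH$ are real derivations.
\end{lem}
\begin{proof}
Let $a\in\cA$, $v\in L$ and $i\geq1$. Let operators on $F$ act on the first factor of $\widetilde\cH$. The definitions give
\begin{align*}
\nabla_0(a\xi)&=a\nabla_0\xi+\delta(a)\cdot\xi,&\nabla_0(\ell(v)\xi)&=\ell(v)\nabla_0\xi,\\
\nabla_i(a\xi)&=a\nabla_i\xi,&\nabla_i(\ell(v)\xi)&=\ell(v)\nabla_i\xi+(1\otimes v^{(i)}\otimes1)\cdot\xi.
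\end{align*}
All $m+1$ maps commute with $\ell(v)^\ast$, since $\ell(v)^\ast$ annihilates the summand whose first factor lies in $F_0$. So the Leibniz rule holds when the left factor is a generator, and hence in general. Reality can likewise be checked on the generators, where it is clear.
\end{proof}

Let $\Delta_d$ be the self-adjoint operator on $F_d$ given by the sum of $\Delta$ over the $d+1$ legs. By orthogonality of the summands above, for $\xi=\sum_d\xi_d\in\tA$ we have
\begin{equation}\label{Eqn=Norms}
\Vert\nabla_0\xi\Vert^2=\sum_d\Vert\Delta_d^{1/2}\xi_d\Vert^2,\qquad\sum_{i=1}^m\Vert\nabla_i\xi\Vert^2=\sum_d d\,\Vert\xi_d\Vert^2 .
\end{equation}
Let $V\subseteq F$ be the form domain of $\bigoplus_d(\Delta_d+d)$, with its graph norm. Since $\cA$ is a core, $\tA$ is dense in $V$. So all $\nabla_i$ extend continuously to $V$.

Fix $h>0$. Put $D_0=\sqrt h\,\nabla_0$ and $D_i=\sqrt m\,\nabla_i$ for $i\geq1$, and write $D=(D_0,\ldots,D_m)$. For $w,w'\in\widetilde\cH^{m+1}$ set
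\[
\fb(w,w')=\tfrac12\langle w_0,w_0'\rangle+\sum_{i=1}^m\langle w_i-w_{i-1},w_i'\rangle .
\]
Then, for some $c_m>0$,
\begin{equation}\label{Eqn=Coercive}
\re\fb(w,w)=\tfrac12\sum_{i=1}^m\Vert w_i-w_{i-1}\Vert^2+\tfrac12\Vert w_m\Vert^2\geq c_m\Vert w\Vert^2 .
\end{equation}
Define
\[
\fa(x,y)=\fb(Dx,Dy),\qquad x,y\in V.
\]
By \eqref{Eqn=Norms} and \eqref{Eqn=Coercive}, this form is densely defined, accretive, continuous and closed. If $\mathcal{G}$ is the associated operator, then $\Psi_t=e^{-t\mathcal{G}}$ is an analytic contraction semi-group on $F$ \cite[Chapter 1]{Ouh}. In particular, $u(t)=\Psi_tx$ is differentiable and lies in $V$ for $t>0$, and
\begin{equation}\label{Eqn=Weak}
\langle u'(t),y\rangle=-\fa(u(t),y)\quad(y\in V),\qquad 2\int_0^\infty\re\fa(u(t),u(t))\,dt\leq\Vert x\Vert^2 .
\end{equation}

The form $\fa$ is a non-symmetric Dirichlet form of the kind studied in \cite{GIS}. We prove the property that we need.

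\begin{prop}\label{Prop=Markov}
The maps $\Psi_t$ and $\Psi_t^\ast$ restrict to normal trace preserving ucp maps on $\tM$.
\end{prop}
\begin{proof}
Let $g:\mathbb{R}\to\mathbb{R}$ be a non-decreasing $C^1$-function with bounded derivative whose zero set is $[0,\infty)$. We first claim that
\begin{equation}\label{Eqn=Monotone}
g(u)\in V\quad\text{and}\quad\re\fa(u,g(u))\geq0\qquad\text{for all }u=u^\ast\in V.
\end{equation}

Suppose that $u\in\tA$. Let $B$ be the operator on $\widetilde\cH$ obtained by applying the divided difference of $g$ to the commuting left and right actions of $u$. Then $0\leq B\leq\Vert g'\Vert_\infty$. By the Leibniz rule and $C^1$-approximation by polynomials, $g(u)\in V$ and $D_ig(u)=BD_iu$. The operator $B$ does not depend on $i$, so
\[
\re\fa(u,g(u))=\re\fb(B^{1/2}Du,B^{1/2}Du)\geq0 .
\]

For general $u$, choose $u_n\in\tA$ converging to $u$ in $V$. As the $D_i$ are real, we may take $u_n$ self-adjoint. Lipschitz functional calculus is continuous in $L_2$, so $g(u_n)\to g(u)$ in $F$. This sequence is bounded in $V$ and hence converges weakly in $V$. Therefore $\fa(u_n,g(u_n))\to\fa(u,g(u))$, which proves \eqref{Eqn=Monotone}.

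Now let $y\in L_2(\tM)$ be positive, let $\varepsilon>0$ and put $u=(1+\varepsilon\mathcal{G})^{-1}y$. Since $\fa(x^\ast,z^\ast)=\overline{\fa(x,z)}$, the vector $u$ is self-adjoint. By \eqref{Eqn=Monotone},
\[
\langle u,g(u)\rangle\leq\langle u,g(u)\rangle+\varepsilon\re\fa(u,g(u))=\langle y,g(u)\rangle\leq0 .
\]
The function $sg(s)$ is non-negative, and strictly positive for $s<0$. So $u\geq0$. Hence $\Psi_t=\lim_n(1+t\mathcal{G}/n)^{-n}$ preserves positivity.

The entrywise extensions of the $D_i$ to $M_n(\tA)$ are again real derivations. The same proof therefore shows that $\Psi_t$ is completely positive, and by duality so is $\Psi_t^\ast$. Finally $D1=0$ gives $\Psi_t1=\Psi_t^\ast1=1$. Both maps thus preserve $\tM$ and the trace. They are normal because they are $L_2$-continuous.
\end{proof}

Our deformation is the ucp map
\[
\alpha=\alpha_{m,h}=\Psi_1\vert_M:M\to\tM .
\]
Its $L_2$-adjoint $\alpha^\ast=P_0\Psi_1^\ast$ is a normal trace preserving ucp map $\tM\to M$.

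\subsection{Expansion by length}
The form $\fa$ was chosen so that it never lowers the length of a word. To make this precise, let $\sigma$ be the shift on $\C^m$, with $\sigma f_i=f_{i+1}$ for $i<m$ and $\sigma f_m=0$. Put $G=m(1-\sigma)$. Let $G_d$ be the sum of $1\otimes G$ over the $d$ letters of $F_d$. It commutes with $\Delta_d$, and $e^{-tG_d}$ is a contraction for $t\geq0$. Set
\[
U_d(t)=e^{-th\Delta_d/2}e^{-tG_d}.
\]
Define $C:\Dom(\Delta_d^{1/2})\to F_{d+1}$ by the formula for $\nabla_0$, with the new factor $K$ identified with $K\otimes f_1\subseteq L$. Then
\begin{equation}\label{Eqn=CBound}
\Vert C\xi\Vert\leq\sqrt{d+1}\,\Vert\Delta_d^{1/2}\xi\Vert .
\end{equation}

\begin{lem}\label{Lem=Duhamel}
Let $x\in L_2(M)$ and $u_d(t)=P_d\Psi_tx$. Then $u_0(t)=U_0(t)x$ and
\[
u_d(t)=\sqrt{hm}\int_0^tU_d(t-s)\,Cu_{d-1}(s)\,ds,\qquad d\geq1.
\]
\end{lem}
\begin{proof}
Take $\xi\in V$ and $y\in V\cap F_d$. With $\xi_{-1}=0$, we have
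\[
\fa(\xi,y)=\tfrac h2\langle\Delta_d^{1/2}\xi_d,\Delta_d^{1/2}y\rangle+\langle G_d\xi_d,y\rangle-\sqrt{hm}\,\langle C\xi_{d-1},y\rangle .
\]
Here the first term is $\frac12\langle D_0\xi,D_0y\rangle$, the last is $-\langle D_0\xi,D_1y\rangle$, and the middle one collects the terms without $D_0$.

For $y\in\Dom(\Delta_d)$ and $0<s<t$, equation \eqref{Eqn=Weak} now gives
\[
\frac{d}{ds}\langle u_d(s),U_d(t-s)^\ast y\rangle=\sqrt{hm}\,\langle U_d(t-s)Cu_{d-1}(s),y\rangle .
\]
By \eqref{Eqn=Coercive}, \eqref{Eqn=Weak} and \eqref{Eqn=CBound}, the function $\Vert Cu_{d-1}(s)\Vert$ is square integrable. We integrate, using $u_0(0)=x$ and $u_d(0)=0$ for $d\geq1$.
\end{proof}

The component of length zero loses $h\cE(x)$ of its squared norm, to first order in $h$. For large $m$, almost all of this reappears in length one.

\begin{prop}\label{Prop=Loss}
There are numbers $\kappa_m\to1$ such that, for every $x\in\cA$,
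\[
\limsup_{h\searrow0}\frac{\Vert x\Vert_2^2-\Vert\alpha_{m,h}(x)\Vert_2^2}{h}\leq(1-\kappa_m)\,\cE(x).
\]
\end{prop}
\begin{proof}
We have $\Vert u_0(1)\Vert^2=\langle e^{-h\Delta}x,x\rangle=\Vert x\Vert_2^2-h\cE(x)+o(h)$. Identify $F_1$ with $\cH\otimes\C^m$. By Lemma \ref{Lem=Duhamel},
\[
h^{-1/2}u_1(1)=\sqrt m\int_0^1U_1(1-s)\big(\delta(e^{-sh\Delta/2}x)\otimes f_1\big)\,ds .
\]
By dominated convergence, this tends to $\delta(x)\otimes w_m$ as $h\searrow0$, where $w_m=\sqrt m\int_0^1e^{-sG}f_1\,ds$. Since $\Vert\alpha(x)\Vert_2^2\geq\Vert u_0(1)\Vert^2+\Vert u_1(1)\Vert^2$, the estimate holds with $\kappa_m=\Vert w_m\Vert^2$.

Let $X_m$ be a Poisson random variable of mean $m$. Then
\[
\langle w_m,f_i\rangle=\sqrt m\int_0^1e^{-ms}\frac{(ms)^{i-1}}{(i-1)!}\,ds=\frac{\mathbb{P}(X_m\geq i)}{\sqrt m}.
\]
So $\kappa_m=\frac1m\sum_{i=1}^m\mathbb{P}(X_m\geq i)^2$. This tends to 1 because $X_m/m\to1$ in probability.
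\end{proof}

\section{Schatten $\cS_p$-estimates and the W$^\ast$CMAP}\label{Sect=CMAP}

We now assume in addition that $Z:=\Tr(e^{-T\Delta})<\infty$.

\subsection{Schatten estimates}
Let $q_j$ be the projection of $L$ onto $\ell_2(\{1,\ldots,j\})\otimes\C^m$. Its second quantization $Q=\widehat{q_j}$ is an orthogonal projection on $F$. It commutes with $P_d$, $\Delta_d$ and $G_d$, and it satisfies $QC=QCQ$.

\begin{prop}\label{Prop=Schatten}
Let $k\geq1$ be an integer and let $h=T/k$. For all $m,j,d$, the operator $QP_d\alpha:L_2(M)\to F_d$ belongs to $\cS_{4k}$.
\end{prop}
\begin{proof}
Iterating Lemma \ref{Lem=Duhamel} and using $QC=QCQ$ gives the strong integral
\begin{equation}\label{Eqn=Dyson}
QP_d\alpha=(hm)^{d/2}\int QU_d(t_d)\;CQU_{d-1}(t_{d-1})\cdots CQU_0(t_0)\;dt_0\cdots dt_{d-1}.
\end{equation}
It is taken over $t_r>0$ with $t_0+\dots+t_d=1$. For $d=0$ it is to be read as $U_0(1)$.

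Put $p=4k$ and $E_r=e^{-h\Delta_r/4}$. Then $E_r^p=e^{-T\Delta_r}$, so
\[
\Tr(QE_r^p)=(jm)^rZ^{r+1},\qquad\Vert QE_r^t\Vert_{\cS_{p/t}}=\big((jm)^rZ^{r+1}\big)^{t/p}\quad(0<t\leq1).
\]
We factor
\[
QU_d(t)=(E_d^te^{-tG_d})(QE_d^t),\qquad CQU_r(t)=(CE_r^te^{-tG_r})(QE_r^t).
\]
The operator $E_d^te^{-tG_d}$ is a contraction. By \eqref{Eqn=CBound} and the spectral theorem,
\[
\Vert CE_r^te^{-tG_r}\Vert\leq\sqrt{r+1}\,(ht)^{-1/2}.
\]

Since $\sum_rt_r/p=1/p$, H\"older's inequality bounds the $\cS_p$-norm of the integrand in \eqref{Eqn=Dyson} by a constant times $(t_0\cdots t_{d-1})^{-1/2}$. This function is integrable. Pairing \eqref{Eqn=Dyson} with finite rank operators shows that the integral belongs to $\cS_p$.
\end{proof}

\subsection{Finite rank approximation}
Let $\mathcal{C}$ be the point-$\sigma$-weak closure of the set of normal finite rank complete contractions on $M$. The singular vectors of a Hilbert-Schmidt map on $L_2(M)$ need not lie in $M$. We deal with this by cutting with a large projection.

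\begin{lem}\label{Lem=HS}
Let $\Xi:M\to M$ be a complete contraction that extends to a Hilbert-Schmidt operator on $L_2(M)$. Then $\Xi\in\mathcal{C}$.
\end{lem}
\begin{proof}
We may assume that $M$ is infinite dimensional. Let $(\xi_i)_i$ be an orthonormal basis of $L_2(M)$ and put $\eta_i=\Xi\xi_i$. Choose $0<c_i\nearrow\infty$ with $\sum_ic_i^2\Vert\eta_i\Vert_2^2<\infty$. Then $y=\sum_ic_i^2\eta_i\eta_i^\ast$ lies in $L_1(M)$.

Let $e=1_{[0,R]}(y)$. Since $eye\leq R$, we have $e\eta_i\in M$, and the row $(c_ie\eta_i)_i$ has norm at most $\sqrt R$. Define normal finite rank maps on $M$ by
\[
\Xi_n(x)=\sum_{i\leq n}\langle x,\xi_i\rangle\,e\eta_i .
\]
The map that sends $x$ to the column $(\langle x,\xi_i\rangle)_i$ is completely contractive, since it restricts the operator $x$ to $\C1\subseteq L_2(M)$. Multiplying the row by the column gives
\[
\Vert\Xi_{n'}-\Xi_n\Vert_\cb\leq\sqrt R/c_n,\qquad n'>n.
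\]
So $\Xi_n$ converges in the completely bounded norm, and its limit is the complete contraction $e\,\Xi(\,\cdot\,)$. Rescaling the $\Xi_n$ shows that this limit is in $\mathcal{C}$. Finally, $e\to1$ strongly as $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Take integers $m,k,j\geq1$ and $0<r<1$, and put $h=T/k$. Consider the normal trace preserving ucp map
\[
\Theta=\alpha^\ast\circ\widehat{rq_j}\circ\alpha=\sum_{d\geq0}r^d\Theta_d,\qquad\Theta_d=\alpha^\ast QP_d\alpha .
\]
By Lemma \ref{Lem=Pd}, $\Vert\Theta_d\Vert_\cb\leq2(d+1)$. So the series
\[
\Theta^k=\sum_{d_1,\ldots,d_k\geq0}r^{d_1+\dots+d_k}\,\Theta_{d_1}\cdots\Theta_{d_k}
\]
converges absolutely in the completely bounded norm.

On $L_2(M)$ we have $\Theta_d=(QP_d\alpha)^\ast(QP_d\alpha)$, which lies in $\cS_{2k}$ by Proposition \ref{Prop=Schatten}. Each product $\Theta_{d_1}\cdots\Theta_{d_k}$ is therefore Hilbert-Schmidt. The completely bounded norms of the partial sums tend to $\Vert\Theta^k\Vert_\cb=1$. Applying Lemma \ref{Lem=HS} to the normalized partial sums gives $\Theta^k\in\mathcal{C}$.

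It remains to choose the parameters so that $\Theta^k$ is close to the identity. On $L_2(M)$ we have $0\leq\Theta\leq1$, and so
\begin{equation}\label{Eqn=Close}
\Vert x-\Theta^kx\Vert_2^2\leq\langle(1-\Theta^k)x,x\rangle\leq k\langle(1-\Theta)x,x\rangle .
\end{equation}
Let $Y\subseteq\cA$ be finite and let $\varepsilon>0$. We make three choices in order.
\begin{enumerate}
\item Choose $m$ such that $T(1-\kappa_m)\cE(x)<\varepsilon$ for all $x\in Y$.
\item By Proposition \ref{Prop=Loss}, choose $k$ such that $k(\Vert x\Vert_2^2-\Vert\alpha(x)\Vert_2^2)<\varepsilon$ for all $x\in Y$.
\item As $r\to1$ and $j\to\infty$, we have $\langle\Theta x,x\rangle\to\Vert\alpha(x)\Vert_2^2$. Choose $r$ and $j$ such that the right hand side of \eqref{Eqn=Close} is less than $\varepsilon$ for all $x\in Y$.
\end{enumerate}
The maps $\Theta^k$ are contractions on both $M$ and $L_2(M)$, and $\cA$ is dense in $L_2(M)$. Hence $\id_M\in\mathcal{C}$, so $M$ has the W$^\ast$CMAP.

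The trace condition implies that $\Delta$ has compact resolvent. Strong solidity now follows from Theorem \ref{Thm=OP}.
\end{proof}

\subsection{Group algebras}
We first record the cocycle that we use for hyperbolic groups. The construction is that of Bourdon-Pajot \cite{BoPa} and Bourdon \cite{Bou}. We recall it because we need the rate of growth.

\begin{lem}\label{Lem=Hyp}
Let $\Gamma$ be a non-elementary hyperbolic group whose boundary has Ahlfors regular conformal dimension less than 2. Then there are a cocycle $b$ into a finite multiple of $\ell_2(\Gamma)$ and constants $c,R>0$ such that $\Vert b(g)\Vert^2\geq c(|g|-2R)$ for all $g\in\Gamma$.
\end{lem}
\begin{proof}
Fix a visual metric on $\partial\Gamma$ with parameter $\epsilon$. By hypothesis it is quasi-symmetric to an Ahlfors $\beta$-regular metric $\varrho$ with $\beta<2$. For $x\in\Gamma$, choose $\omega(x)\in\partial\Gamma$ such that $x$ lies uniformly close to a geodesic ray from the identity to $\omega(x)$. Let $B_x$ be the visual ball about $\omega(x)$ of radius $c_1e^{-\epsilon|x|}$. We take $c_1$ so large that $B_x$ contains $\omega(xs)$ for every generator $s$. Let $r_x$ be the $\varrho$-diameter of $B_x$.

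The balls $B_x$ with $|x|=n$ have overlap bounded independently of $n$. By quasi-symmetry, each contains a $\varrho$-ball of radius comparable to $r_x$. Ahlfors regularity then gives $\sup_n\sum_{|x|=n}r_x^\beta<\infty$. Quasi-symmetries of bounded uniformly perfect spaces are H\"older continuous \cite[Chapter 11]{Hei}, so $r_x$ decays exponentially in $|x|$. As $\beta<2$, we get $\sum_xr_x^2<\infty$. For each $\varrho$-Lipschitz function $u$, the formula
\[
b_u(g)(x)=u(\omega(x^{-1}g))-u(\omega(x^{-1}))
\]
therefore defines a cocycle into the left regular representation.

Let $R$ be a large integer. Suppose that $x$ lies on a geodesic from the identity to $g$, at distance at least $R$ from both ends. Then $x^{-1}$ and $x^{-1}g$ have Gromov product 0 and length at least $R$. By hyperbolicity, the Gromov product of $\omega(x^{-1})$ and $\omega(x^{-1}g)$ is uniformly bounded. So their $\varrho$-distance is at least a constant $3\theta>0$.

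Let $z_1,\ldots,z_N$ be a $\theta$-net for $\varrho$, put $u_i=\varrho(\,\cdot\,,z_i)$ and set $b=\bigoplus_ib_{u_i}$. Each $x$ as above contributes at least $\theta^2$ to $\Vert b(g)\Vert^2$.
\end{proof}

\begin{proof}[Proof of Theorem B]
View $b(g)$ as an element of $\ell_2(\Gamma;K)$. By Schoenberg's theorem, $\Delta g=\Vert b(g)\Vert^2g$ generates a quantum Markov semi-group on $\cL(\Gamma)$. The group algebra $\C[\Gamma]$ is a core for $\Delta^{1/2}$. The cocycle identity shows that
\[
\delta(g)=\sum_{x\in\Gamma}x\otimes b(g)(x)\otimes x^{-1}g
\]
defines a derivation into $\cH$. The vectors $\delta(g)$ are mutually orthogonal and have norm $\Vert b(g)\Vert$. So the semi-group is strictly gradient coarse, and $\Tr(e^{-T\Delta})=\sum_ge^{-T\Vert b(g)\Vert^2}$.

By Theorem A, $\cL(\Gamma)$ has the W$^\ast$CMAP. This is equivalent to $\Lambda_\cb(\Gamma)=1$ \cite[Section 12.3]{BrOz}. A finitely generated group grows at most exponentially, so the series converges for large $T$ whenever $\Vert b(g)\Vert^2$ grows at least linearly. The last assertion follows from Lemma \ref{Lem=Hyp}.
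\end{proof}

\begin{example}
Let $\Gamma$ be finitely generated. The free effective resistance in its Cayley graph is
\[
R_{\rm eff}(g)=\sup\{|f(g)-f(e)|^2:\Vert df\Vert_{\ell_2}\leq1\}.
\]
The square summable gradients $df$ form a closed invariant subspace of a multiple of $\ell_2(\Gamma)$. The vectors $b(g)$ that represent the functionals $df\mapsto f(g)-f(e)$ form a cocycle, and $\Vert b(g)\Vert^2=R_{\rm eff}(g)$. So linear growth of the resistance implies $\Lambda_\cb(\Gamma)=1$.
\end{example}

\section{Compact resolvent, exactness and the Akemann-Ostrand property}\label{Sect=Exact}

Recall that $M$ satisfies {\bf AO$^+$} if there are a $\sigma$-weakly dense locally reflexive unital C$^\ast$-subalgebra $A$ and a ucp map $\theta:A\otimes_{\min}A^\op\to B(L_2(M))$ such that $\theta(a\otimes b^\op)-ab^\op$ is compact for all $a,b\in A$. We call $\xi\in\cH$ a {\bf bounded vector} if there is a constant $c(\xi)$ with
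\begin{equation}\label{Eqn=BddVector}
\Big\Vert\sum_ix_i\xi y_i\Big\Vert\leq c(\xi)\Big\Vert\sum_ix_i\otimes y_i\Big\Vert_{L_2(M)\otimes L_2(M)}
\end{equation}
for all finite families $x_i,y_i\in M$. Every element of the algebraic tensor product $M\otimes K\otimes M$ is a bounded vector.

\subsection{Localization of matrix norms}
We show that norms in $M_n(\cA)$ can be computed on a spectral subspace of $\Delta$ that does not depend on $n$. We use a continuity argument for resolvents, of the type used for local laws of random matrices. Write $e_\lambda=1_{[0,\lambda]}(\Delta)$.

\begin{prop}\label{Prop=Local}
Assume the hypotheses of Theorem C. Let $E\subseteq\cA$ be a finite dimensional self-adjoint subspace and let $0<\varepsilon<1$. Then there is $\lambda>0$ such that
\[
\Vert(1\otimes e_\lambda)X(1\otimes e_\lambda)\Vert\geq(1-\varepsilon)\Vert X\Vert\qquad\text{for all }n\geq1,\ X\in M_n\otimes E.
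\]
\end{prop}
\begin{proof}
Passing to $2\times2$ matrices, we may assume that $X=X^\ast$ and $\Vert X\Vert=1$. Write $X=\sum_ib_i\otimes a_i$ in a fixed basis of $E$. Then $\sum_i\Vert b_i\Vert\,c(\delta(a_i))\leq c_0$, where $c_0$ depends only on $E$. Choose $\lambda$ so large that $\eta=3c_0/(\varepsilon\sqrt\lambda)$ satisfies
\[
\varepsilon(1-\eta^2)-6\eta\geq\varepsilon/2 .
\]
We work in $L_2(M_n\otimes M)$ with the normalized trace, and apply $\delta$ entrywise. Put $e=1\otimes e_\lambda$. Let $\mu$ be the largest eigenvalue of $eXe$ on the range of $e$. It suffices to prove $X\leq\mu+\varepsilon$, since the same argument applies to $-X$.

Let $z=t+is$ with $\mu+\varepsilon\leq t\leq2$ and $s>0$. Put $R=(z-X)^{-1}$ and
\[
\gamma(z)=\sup\{\Vert Rb\Vert_2:b\in M_n,\ \Vert b\Vert_2=1\}=\Vert(\id\otimes\tau)(R^\ast R)\Vert^{1/2}.
\]
Fix $b\in M_n$ with $\Vert b\Vert_2=1$, and let $\zeta=Rb$. By $C^1$-approximation by polynomials, $\zeta\in\Dom(\delta)$ and
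\[
\delta(\zeta)=R\,\delta(X)\,\zeta=\sum_iRb_i\,(1\otimes\delta(a_i))\,\zeta .
\]
Applying \eqref{Eqn=BddVector} to each matrix entry gives
\[
\Vert Rb_i(1\otimes\delta(a_i))\zeta\Vert^2\leq c(\delta(a_i))^2\big\langle b_i^\ast(\id\otimes\tau)(R^\ast R)b_i\,\zeta,\zeta\big\rangle .
\]
Hence
\begin{equation}\label{Eqn=ResEnergy}
\Vert\delta(\zeta)\Vert\leq c_0\,\gamma(z)\Vert\zeta\Vert_2 .
\end{equation}

Suppose that $\gamma(z)\leq3/\varepsilon$. Then \eqref{Eqn=ResEnergy} gives $\Vert(1-e)\zeta\Vert_2\leq\eta\Vert\zeta\Vert_2$. Since $\Vert t-X\Vert\leq3$, we find
\[
\Vert\zeta\Vert_2\geq\re\langle b,\zeta\rangle=\langle(t-X)\zeta,\zeta\rangle\geq\langle(t-X)e\zeta,e\zeta\rangle-6\eta\Vert\zeta\Vert_2^2\geq\frac\varepsilon2\Vert\zeta\Vert_2^2 .
\]
Thus $\gamma(z)\leq3/\varepsilon$ implies $\gamma(z)\leq2/\varepsilon$. The function $s\mapsto\gamma(t+is)$ is continuous and tends to 0 at infinity. Therefore $\gamma(t+is)\leq2/\varepsilon$ for all $s>0$.

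Let $\nu$ be the spectral measure of $X$ with respect to the trace. Taking $b=1$ gives $\int|z-y|^{-2}d\nu(y)\leq4/\varepsilon^2$, and so $\nu([t-s,t+s])\leq8s^2/\varepsilon^2$. Cover $[\mu+\varepsilon,2]$ by $O(1/s)$ such intervals and let $s\to0$. We get $\nu([\mu+\varepsilon,2])=0$. As the trace is faithful, $X\leq\mu+\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Let $A$ be the C$^\ast$-closure of $\cA$. The projections $e_\lambda$ have finite rank. By Proposition \ref{Prop=Local}, every finite dimensional subspace of $\cA$ embeds almost completely isometrically into a matrix algebra. By perturbation, the same holds for $A$. This property characterizes exactness \cite[Chapter 17]{Pis}. In particular, $A$ is locally reflexive \cite[Chapter 9]{BrOz}.

For the map $\theta$ we use the argument of Baaj and Julg \cite{BaJu}. Let $y$ be the left or right action of an element of $\cA$ on $L_2(M)\oplus\cH$. By the Leibniz rule and \eqref{Eqn=BddVector}, both $y$ and $y^\ast$ preserve $\Dom(\delta)$ and have bounded commutator with $\delta$. Taking adjoints shows the same for $\delta^\ast$, and hence for the self-adjoint operator
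\[
\mathcal{D}=\begin{pmatrix}0&\delta^\ast\\ \delta&0\end{pmatrix}.
\]
With $R_\pm(s)=(\mathcal{D}\pm i\sqrt{1+s^2})^{-1}$, we have the norm convergent integral
\[
[y,\mathcal{D}(1+\mathcal{D}^2)^{-1/2}]=\frac1\pi\sum_\pm\int_0^\infty R_\pm(s)[\mathcal{D},y]R_\pm(s)\,ds .
\]
The restriction of $R_\pm(s)$ to $L_2(M)$ is compact, since its squared modulus is $(\Delta+1+s^2)^{-1}$. So $S=\delta(1+\Delta)^{-1/2}$ intertwines the left and right actions of $A$ modulo compact operators. Moreover, $1-S^\ast S=(1+\Delta)^{-1}$ is compact.

Let $\pi$ be the representation of $A\otimes_{\min}A^\op$ on $\cH$, and let $\phi$ be any state on this algebra. Then $\theta=S^\ast\pi(\,\cdot\,)S+\phi(\,\cdot\,)(1-S^\ast S)$ is the required ucp map.
\end{proof}

\subsection{Free Laplacians}
Let $M$ be generated by algebraically free self-adjoint elements $x_1,\ldots,x_n$, and let $\cA$ be the algebra of polynomials in them. The free difference quotients $\partial_i:\cA\to\cA\otimes\cA$ are the derivations with $\partial_ix_j=1\otimes1$ if $i=j$, and $\partial_ix_j=0$ otherwise.

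Suppose that the conjugate variables $\xi_i=\partial_i^\ast(1\otimes1)$ exist. Then $\delta=(\partial_1,\ldots,\partial_n)$ is a closable real derivation, and $\Delta=\delta^\ast\overline\delta$ is the {\bf free Laplacian}. Each $\delta(a)$ is a bounded vector, so Theorem C applies whenever $\Delta$ has compact resolvent.

The conjugate variables are {\bf Lipschitz} if they lie in $\Dom(\overline\delta)$ and $\overline\partial_j\xi_i\in M\overline\otimes M^\op$ for all $i,j$. This holds when they are polynomials, and for all finite $q$-Gaussian tuples with $-1<q<1$ \cite{MiSp}. Let $\Delta^{(2)}=\Delta\otimes1+1\otimes\Delta$, acting on $(L_2(M)\otimes L_2(M))^n$. For Lipschitz conjugate variables, Dabrowski \cite[Section 2, in particular Lemma 19]{Dab} proved the following.
\begin{enumerate}
\item[(i)] The maps $(\tau\otimes\id)\partial_i$ and $(\id\otimes\tau)\partial_i$ are bounded on $L_2(M)$.
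\item[(ii)] For $x\in\Dom(\Delta^{3/2})$ we have $\delta(x)\in\Dom(\Delta^{(2)})$ and $\delta(\Delta x)=(\Delta^{(2)}+\mathcal{J})\delta(x)$. Here $\mathcal{J}$ is the bounded operator given by the matrix $(\overline\partial_j\xi_i)_{i,j}$.
\end{enumerate}

\begin{proof}[Proof of Theorem D]
For $k\geq1$, let $V_k$ be the spectral subspace of $\Delta$ for the interval $(k-1,k]$, and let $N_k=\dim V_k<\infty$. We derive a quadratic recursive bound on $N_k$.

Fix an integer $a\geq2(\Vert\mathcal{J}\Vert+1)$, and put $R=a+2$ and $e=e_R$. For $x\in V_k$ we have $\Vert\delta((\Delta-k)x)\Vert\leq\Vert\delta(x)\Vert$. So (ii) gives $\Vert(\Delta^{(2)}-k)\delta(x)\Vert\leq\frac a2\Vert\delta(x)\Vert$, and therefore
\begin{equation}\label{Eqn=High}
\Vert1_{(k+a,\infty)}(\Delta^{(2)})\delta(x)\Vert\leq\tfrac12\Vert\delta(x)\Vert .
\end{equation}

For a polynomial $p$ we have $p\,\partial_ix=\partial_i(px)-(\partial_ip)x$. By (i), the map $x\mapsto(\tau\otimes\id)(p\,\partial_ix)$ is thus bounded on $L_2(M)$. Approximate $e$ within $1/8$ in norm by a finite sum of rank one operators built from polynomials. This gives a constant $c$ with
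\[
\Vert(e\otimes1)\delta(x)\Vert\leq\tfrac18\Vert\delta(x)\Vert+c\Vert x\Vert_2,\qquad x\in\Dom(\delta).
\]
The same holds for $1\otimes e$. On $V_k$ we have $\Vert\delta(x)\Vert^2\geq(k-1)\Vert x\Vert_2^2$. So there is $k_0$ such that, for $k>k_0$ and $0\neq x\in V_k$,
\begin{equation}\label{Eqn=Low}
\Vert(e\otimes1)\delta(x)\Vert+\Vert(1\otimes e)\delta(x)\Vert<\tfrac12\Vert\delta(x)\Vert .
\end{equation}

The projections in \eqref{Eqn=High} and \eqref{Eqn=Low} commute. Hence $(e^\perp\otimes e^\perp)1_{[0,k+a]}(\Delta^{(2)})\,\delta$ is injective on $V_k$ for $k>k_0$. Counting dimensions, we obtain
\begin{equation}\label{Eqn=Catalan}
N_k\leq n\sum_{\substack{i,j>R\\ i+j\leq k+a+1}}N_iN_j,\qquad k>k_0.
\end{equation}
In this sum $i,j<k$.

For $0<z\leq\frac12$, put $Z_l=\sum_{R<k\leq l}N_kz^k$ and $c'=\sum_{k\leq k_0}N_k$. By \eqref{Eqn=Catalan},
\[
Z_l\leq c'z^{R+1}+2n\,z^{-a-1}Z_{l-1}^2 .
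\]
Take $z=(c'+2n)^{-1}$. If $Z_{l-1}\leq z^R$, then $Z_l\leq(c'+2n)z^{R+1}=z^R$, because $2R-a-1=R+1$. As $Z_R=0$, induction shows that $\sum_kN_kz^k<\infty$. So $\Tr(e^{-T\Delta})<\infty$ for $T=-\log z$. The remaining assertions follow from Theorems A and C.
\end{proof}

\end{document}
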